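\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\loc}{loc}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Quantum multiplication by divisors in small crepant resolutions}
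\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to Y$ be a crepant resolution of any dimension which is small in the sense of Goresky and MacPherson. We give a finite formula, free of virtual classes, for the contribution of the contracted curves to quantum multiplication by divisors. Together with a congruence modulo primes, it shows that this contribution is a finite sum of logarithmic derivatives of polynomials, with constant Steinberg correspondences as coefficients. No symplectic form, group action or quotient presentation is assumed. The statement fails for semismall resolutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of quantum multiplication by divisors. For the cotangent bundle of $G/P$, Su \cite{Su} showed that its quantum part is a finite sum of constant operators multiplied by logarithmic derivatives of polynomials in the Novikov variables. We prove that such a formula holds for every small crepant resolution.

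Let $\pi:X\to Y$ be a projective birational morphism from a smooth complex variety of dimension $m$ to a normal quasi-projective variety. Let $E\subset X$ be the exceptional locus, and put $Z=E\times_YE$. We call $\pi$ \emph{crepant} if $K_Y$ is Cartier and $K_X=\pi^*K_Y$, and \emph{small} if
\[\dim Z\leq m-1.\]
This is smallness in the sense of intersection cohomology, and it implies $\dim E\le m-2$. Examples are the contractions underlying threefold flops, ordinary flops and Grassmannian flops. The twistor deformation of a conical symplectic resolution is another example, and this is how $T^*(G/P)$ fits in.

The published formulas concern special families. For threefolds one deforms to rigid curves, see \cite{Wilson}, \cite{BKL}. Simple ordinary flops were treated by localization in \cite{LLW}. Hilbert schemes of the plane, Springer resolutions, hypertoric varieties and Nakajima varieties were studied in \cite{OP}, \cite{BMO}, \cite{MS} and \cite{MO}, and symmetric quiver varieties in \cite{COZZ}. All of these higher dimensional calculations depend on a torus action. For symplectic resolutions, a general formula is conjectured in \cite{Okounkov}.

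We need some notation. Fix $\pi$-ample divisors $D_1,\dots,D_r$, for instance a basis of the relative N\'eron--Severi group. The \emph{degree} of a curve $C$ is $d=(D_i\cdot C)_i\in\ZZ^r$. For $D=\sum a_iD_i$ with $a_i\in\ZZ$, put
\[(D,d)=\sum a_id_i,\qquad \partial_D=\sum a_iq_i\frac{\partial}{\partial q_i},\qquad q^d=\prod q_i^{d_i}.\]
Let $Z_1,\dots,Z_k$ be the components of $Z$ of dimension $m-1$, and let $\cZ=\ZZ^k$ be the group of cycles they generate. For $d\ne0$, the space $\overline M_{0,2}(X/Y,d)$ of stable maps to the fibers of $\pi$ has virtual dimension $m-1$. So we get cycles
\[L_d=ev_*[\overline M_{0,2}(X/Y,d)]^{\vir}\in\cZ\otimes\QQ,\]
which act on cohomology as correspondences. By the divisor equation, the quantum product defined by the contracted curves is
\[D\ast{}=D\cup{}+Q_D(q),\qquad Q_D(q)=\sum_{d\neq0}(D,d)\,L_d\,q^d.\]
When $Y$ is affine, every compact curve is contracted and $\ast$ is the whole small quantum product. If a torus acts, the same cycles give the equivariant product. Our main result is the following.

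\begin{thm}\label{main}
Let $\pi$ be a small crepant resolution. There are finitely many irreducible polynomials $P\in\ZZ[q_1,\dots,q_r]$ with $P(0)=1$, and cycles $R_P\in\cZ\otimes\QQ$, such that for every $D$
\[D\ast{}=D\cup{}-\sum_P\frac{\partial_DP}{P}\,R_P.\]
\end{thm}

In particular, the quantum connection in the divisor directions is rational and has regular singularities. The polynomials and the cycles are determined by a classical calculation.

\begin{thm}\label{formula}
Let $\Delta(q)$ be the $k\times k$ matrix and $B_D(q)$ the vector defined in Equation (\ref{def}) by ordinary intersection multiplicities on a space of rational curves. Their entries lie in $\ZZ[q_1,\dots,q_r]$, we have $\Delta(0)=1$, and
\[Q_D(q)=\Delta(q)^{-1}B_D(q).\]
The polynomials in Theorem \ref{main} can be taken to be the irreducible factors of $\det\Delta$.
\end{thm}

Smallness cannot be weakened to semismallness, see Subsection \ref{sharp}.

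In the examples above, each $P$ divides some $1-q^\alpha$, and the conjecture in \cite{Okounkov} includes this property. We do not prove it. We only reduce it to a growth estimate.

\begin{cor}\label{growth}
The coefficients of $L_d$ grow subexponentially in $d$ if and only if there are finitely many degrees $\alpha$ and cycles $\mathsf L_\alpha\in\cZ\otimes\QQ$ such that for every $D$
\[D\ast{}=D\cup{}+\sum_\alpha(D,\alpha)\frac{q^\alpha}{1-q^\alpha}\,\mathsf L_\alpha.\]
\end{cor}

The idea is to let the contracted curves appear as bubbles on a family of free rational curves. Once the bubbles are collapsed, a dimension count shows that the virtual class is an ordinary fundamental class, and that it vanishes locally in all but finitely many degrees. A divisor relation then becomes a linear recurrence for the $L_d$. To supply free curves, we first realize the singularities of $Y\times\mathbb A^1$ on a rational variety.

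Several ingredients come from elsewhere. The use of Newton's method is modeled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Drinfeld}. McLean \cite{McLean} also recovers quantum products from curves away from an exceptional locus, by Floer theory. Our divisor relation is a version with supports of one in \cite{LP}. The congruence in Section \ref{log} is of the kind implied by the genus zero integrality conjectured in \cite{KP} and proved for closed semipositive manifolds in \cite{IP}; its proof is in the spirit of quantum Steenrod operations \cite{SW}. For the passage from such congruences to logarithmic derivatives, compare \cite{Minton}.

Here is the plan. Section \ref{model} constructs the rational model. In Section \ref{curves} we study its rational curves and define $\Delta$ and $B_D$. Theorem \ref{formula} is proved in Section \ref{quantum}, except for its last sentence, which is proved with Theorem \ref{main} in Section \ref{log}. Section \ref{examples} contains examples.

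\section{A rational model}\label{model}

We show here that $X$ may be assumed to contain many rational curves.

\begin{prop}\label{rational}
There is a small crepant resolution $X'\to Y'$, with exceptional locus $E'$ and relatively ample divisors $D'_1,\dots,D'_r$, such that:
\begin{enumerate}
\item the cycles $Z_i$ for $X$ and for $X'$ are in bijection, and this bijection identifies the cycles $L_d$;
\item $X'$ is open in a smooth projective rational variety $\overline X$, and the complement of $X'\setminus E'$ in $\overline X$ has codimension at least $2$.
\end{enumerate}
Here $Y'$ is a separated normal variety, not necessarily quasi-projective.
\end{prop}

\subsection{Newton's method}
Replacing $Y$ by an affine open subset which meets the image of every $Z_i$ does not change the coefficients of $L_d$. So let $Y=\Spec A$. Then $X$ is the blowup of a nonzero ideal $I\subset A$.

Choose a Noether normalization $A_0=\CC[a_1,\dots,a_m]\subset A$ and an element $y\in A$ generating the extension of fraction fields. Let $h\in A_0[T]$ be its minimal polynomial. Every sufficiently divisible nonzero $\delta\in A_0$ has the following properties:
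\begin{itemize}
\item $A[\delta^{-1}]=A_0[\delta^{-1},y]$, and $g(y)h'(y)=\delta$ for some $g\in A_0[T]$;
\item $\delta\in I$, and the divisors $D_i$ are supported on $\{\delta=0\}$.
\end{itemize}
Let $\xi$ be a new variable, and put
\[w=y+\delta^2\xi,\qquad A'=A_0[w,\delta^{-1}]\subset A[\xi,\delta^{-1}].\]
Then $\Spec A'$ is open in $\mathbb A^{m+1}$.

\begin{lem}\label{dense}
$A'$ is dense in $A[\xi,\delta^{-1}]$ for the topology defined by the subgroups $\delta^jA[\xi]$.
\end{lem}
\begin{proof}
The polynomial $\nu(T)=T-\delta^{-1}g(T)h(T)$ satisfies $\nu(y)=y$ and $\nu'(y)=0$. Hence $\nu$ maps $y+\delta^jA[\xi]$ into $y+\delta^{2j-1}A[\xi]$. The elements $w,\nu(w),\nu(\nu(w)),\dots$ of $A'$ therefore converge to $y$. The closure of $A'$ is a subring containing $A_0[\delta^{-1}]$, $y$ and $\xi=\delta^{-2}(w-y)$, so it is everything.
\end{proof}

\subsection{Proof of Proposition \ref{rational}}
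By Lemma \ref{dense}, there are $s_1,\dots,s_l\in A'\cap A[\xi]$ which generate the algebra $A[\xi]/(\delta)$. Let $A_1$ be the normalization of $A_0[w,s_1,\dots,s_l]$. Since $A'$ and $A[\xi]$ are normal, $A_1$ lies in both, and $A_1[\delta^{-1}]=A'$. Consider the dominant morphism
\[\varphi:Y\times\mathbb A^1\to\Spec A_1.\]
Its base change to $\{\delta=0\}$ is a closed immersion, so $\varphi$ is unramified along $\{\delta=0\}$. A dominant unramified morphism from a variety to a normal variety is \'etale \cite[I, 9.5]{SGA}. So $\varphi$ is \'etale along $\{\delta=0\}$, and the closed immersion is also open. Remove from $\Spec A_1$ the rest of $\{\delta=0\}$, and call the result $Y_1$. Now $\varphi$ identifies the two subschemes $\{\delta=0\}$ and all their infinitesimal neighborhoods.

As $\delta\in I$, the ideal $IA[\xi]$ is the pullback of an ideal sheaf on $Y_1$ containing $\delta$. Let $X_1\to Y_1$ be its blowup. Near $\{\delta=0\}$, the pullback of $X_1$ under $\varphi$ is $X\times\mathbb A^1$. Away from $\{\delta=0\}$, both $X_1$ and $Y_1$ equal $\Spec A'$. Hence $X_1$ is smooth and rational, and it is a small crepant resolution with exceptional locus $E_1=E\times\mathbb A^1$. The divisors $D_i\times\mathbb A^1$ descend to $X_1$ because of their supports.

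All contracted curves lie over $\{\delta=0\}$. So $\varphi$ identifies $\overline M_{0,2}(X_1/Y_1,d)$ with $\overline M_{0,2}(X/Y,d)\times\mathbb A^1$, together with the obstruction theories. Thus $Z_i\mapsto Z_i\times\mathbb A^1$ identifies the cycles $L_d$.

Finally, take a smooth projective compactification $\overline X$ of $X_1$, and extend the divisors to it. The closure $\overline E_1$ has codimension at least $2$. Let $X'=X_1\cup(\overline X\setminus\overline E_1)$, and let $Y'$ be obtained by gluing $Y_1$ and $\overline X\setminus\overline E_1$ along $X_1\setminus E_1$. The map $X'\to Y'$ is proper and surjective, so $Y'$ is separated. Its exceptional locus is still $E_1$. \qed

\medskip
Until the end of Section \ref{log}, we replace $X\to Y$ by this model, and $m$ denotes its dimension.

\section{Rational curves on $Y$}\label{curves}

Let $S=\pi(E)$ and $\cT=\pi_*T_X$, and let $v$ be the coordinate on $\PP^1$. A map $s:\PP^1\to Y$ with $s(\infty)\notin S$ has a unique lift $\tilde s:\PP^1\to X$. We call such a map \emph{good} if
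\[H^1(\PP^1,s^*\cT(-1))=0,\]
that is, if $s^*\cT$ modulo torsion is a sum of line bundles of nonnegative degree.

\subsection{Good curves}
We use two facts from \cite[IV.3.9 and II.3.7]{Kollar}. First, through every point of $\overline X$ there is a map $f:\PP^1\to\overline X$ with $f^*T_{\overline X}$ ample. Second, if $f^*T_{\overline X}(-c)$ is globally generated, then a general deformation of $f$ which agrees with $f$ modulo $v^c$ maps $\PP^1\setminus\{0\}$ away from any given closed subset of codimension at least $2$.

\begin{lem}\label{good}
\leavevmode
\begin{enumerate}
\item Goodness is an open condition in families.
\item If $s$ is good, then $\tilde s$ is free, that is, $H^1(\tilde s^*T_X(-1))=0$.
\item For $p\ge1$, the map $s(v)$ is good if and only if $s(v^p)$ is good.
\item For every $x\in E$, there is a good map $s$ with $\tilde s(0)=x$.
\end{enumerate}
\end{lem}
\begin{proof}
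Part (1) holds because top cohomology commutes with base change. Part (2) holds because $s^*\cT\to\tilde s^*T_X$ is generically an isomorphism. Part (3) is clear from the splitting type.

For (4), choose $f$ with $f(0)=x$ and $f^*T_{\overline X}$ ample. After a deformation, $f$ maps $\PP^1\setminus\{0\}$ into $X\setminus E$. So the cokernel of $(\pi f)^*\cT\to f^*T_X$ is killed near $0$ by some power $v^c$. By Nakayama's lemma, this property of $f$ depends only on $f$ modulo $v^{c+1}$.

Compose $f$ with a polynomial of degree $c+1$ having a simple zero at $0$, and take a general deformation $f'$ of the composite which is fixed modulo $v^{c+1}$. Then $f'^*T_X(-c-1)$ is globally generated, and $f'$ maps $\PP^1\setminus\{0\}$ into $X\setminus E$. For $s=\pi f'$, the image of $s^*\cT$ in $f'^*T_X$ contains $f'^*T_X(-c[0])$. Hence $s$ is good.
\end{proof}

\subsection{The cycles $V_d$}
Fix $\kappa\geq0$ and put $n=m+\kappa$. Let $U_\kappa$ be the space of good maps with $\deg s^*K_Y=-\kappa$. It is open in $\Hom(\PP^1,Y)$, which is a separated algebraic space locally of finite type \cite{Artin}. All our statements are local on $U_\kappa$, so we tacitly work over open subsets of finite type.

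Let $H_d\subset\Hom(\PP^1,X)$ be the open subscheme of maps $f$ of degree $d$ with $\pi f\in U_\kappa$. By Lemma \ref{good} and crepancy, $H_d$ is smooth of dimension $n$ for every $d$, and evaluation at any point of $\PP^1$ is a smooth map $H_d\to X$. The map $\coprod_dH_d\to U_\kappa$ is bijective. Over an open subset of finite type, its source is of finite type. Indeed, the lift at the generic point of a subvariety spreads out to an open part of it, and we conclude by noetherian induction. In particular, only finitely many $d$ occur there.

Define
\[\cU_\kappa=\{(s,x)\in U_\kappa\times X\mid s(0)=\pi(x)\},\qquad \cE_\kappa=\{(s,x)\in\cU_\kappa\mid x\in E\}.\]
Let $\cU^\circ_\kappa\subset\cU_\kappa$ be the open subset where $s(\PP^1)$ misses $S$. It is isomorphic to an open subset of $\coprod_dH_d$.

\begin{lem}\label{dim}
The complement of $\cU^\circ_\kappa$ in $\cU_\kappa$ has dimension at most $n-1$.
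\end{lem}
\begin{proof}
The map
\[\coprod_dH_d\times_XZ\to\cE_\kappa,\qquad (f,(f(0),x))\mapsto(\pi f,x),\]
is bijective. By smallness, its source has dimension at most $\kappa+m-1$. The other points of the complement correspond to maps in $\coprod H_d$ which meet $E$. These have dimension at most $n-1$, since $H_d\times\PP^1\to X$ is smooth and $E$ has codimension at least $2$.
\end{proof}

Let $V_d$ be the closure of $H_d\cap\cU^\circ_\kappa$ in $\cU_\kappa$, with its reduced structure. It is empty or of pure dimension $n$. Let $\iota$ be the diagonal embedding of $X$. For $\zeta\in\cZ$, we have the convolution
\[[V_d]\circ\zeta=pr_*\,\iota^!([V_d]\times\zeta)\in A_{n-1}(\cE_\kappa),\]
where $pr:\cU_\kappa\times_XZ\to\cE_\kappa$ is the proper map $(s,x,x')\mapsto(s,x')$. By Lemma \ref{dim}, this class is a well-defined cycle.

\subsection{The matrix $\Delta$ and the vectors $B_D$}
Fix $D$. Since $s(\infty)$ lies in $Y\setminus S=X\setminus E$, there is a line bundle $\cN$ on $\cU_\kappa$ with fibers $\cO(D)_{s(\infty)}\otimes\cO(D)_x^{-1}$. For $f\in H_d$, put $e=(D,d)$, and let $\sigma$ be a rational section of $f^*\cO(D)$ with divisor $e[\infty]$. Then
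\[\tau_d(f)=(v^e\sigma)(\infty)\otimes\sigma(0)^{-1}\]
does not depend on the choice of $\sigma$. This defines a rational section $\tau_d$ of $\cN$ on $V_d$. Let $\dv\tau_d$ be its Weil divisor. A rotation $v\mapsto\lambda v$ preserves $V_d$ and multiplies $\tau_d$ by $\lambda^{\pm e}$.

By Lemma \ref{good}(4), for each $j=1,\dots,k$ there are $\kappa$ and a degree $d^{(j)}$ for which $H_{d^{(j)}}\times_XZ_j$ is nonempty. Choose one of its irreducible components, and let $\Gamma_j\subset\cE_\kappa$ be the closure of its image. This is a component of $\cE_\kappa$ of dimension $n-1$. Define
\begin{equation}\label{def}
\Delta_{ji}(q)=\sum_bq^b\mult_{\Gamma_j}\big([V_{d^{(j)}+b}]\circ[Z_i]\big),\qquad
B_{D,j}(q)=\sum_bq^b\mult_{\Gamma_j}\big(\dv\tau_{d^{(j)}+b}\big).
\end{equation}
Both sums are finite, since only finitely many $V_d$ are nonempty over an open subset of finite type.

\section{Quantum multiplication by divisors}\label{quantum}

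We now compare the cycles $V_d$ with spaces of stable maps. In this section we restrict to the open subset of $U_\kappa$ where $s(1)\notin S$. Nothing is lost, because its translates under rotations cover $U_\kappa$.

\subsection{Stable maps}
Let $G_d$ be the stack of genus zero stable maps $f:(C,p_0,p_1,p_\infty)\to X$ of degree $d$ of the following form. The curve $C$ has a main component $\PP^1$, on which $p_1=1$ and $p_\infty=\infty$, and on which $f$ is the lift of some $s\in U_\kappa$. The rest of $C$ consists of trees mapped to fibers of $\pi$. The point $p_0$ is either $0\in\PP^1$ or lies on a tree attached at $0$.

These conditions say that the stabilization of $\pi f$ has irreducible domain and belongs to our open subset of $U_\kappa$. So $G_d$ is open in $\overline M_{0,3}(\overline X)$, and it has a virtual class of dimension $n$. The map
\[\epsilon:G_d\to\cU_\kappa,\qquad f\mapsto(s,f(p_0)),\]
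is proper. Indeed, $G_d$ is the space of stable maps to the fibers of the projective morphism $X\times_Y(U_\kappa\times\PP^1)\to U_\kappa$ which have degree $d$, have degree one over $\PP^1$, and have their marked points over $0,1,\infty$.

Let $G_d\to\widehat{\cU}_d\to\cU_\kappa$ be the Stein factorization of $\epsilon$. Over $\cU_\kappa^\circ$ there are no trees, so $G_d$ and $\widehat\cU_d$ both coincide there with $H_d\cap\cU^\circ_\kappa$. Let $\widehat V_d$ be the closure of this open set in $\widehat\cU_d$. It is finite and birational over $V_d$.

\begin{lem}\label{push}
The pushforward of $[G_d]^{\vir}$ to $\widehat\cU_d$ is $[\widehat V_d]$. In particular, $\epsilon_*[G_d]^{\vir}=[V_d]$.
\end{lem}
\begin{proof}
The two classes agree over $\cU^\circ_\kappa$, where the maps are unobstructed. By Lemma \ref{dim}, the rest of $\widehat\cU_d$ has dimension less than $n$.
\end{proof}

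\subsection{The divisor relation}

\begin{prop}\label{relation}
The section $\tau_d$ is regular and invertible on the normalization of $V_d$ away from the preimage of $\cE_\kappa$. As cycles on $\cE_\kappa$,
\[\dv\tau_d=\sum_{b\ne0}(D,b)\,[V_{d-b}]\circ L_b.\]
\end{prop}
\begin{proof}
Let $\mathfrak M$ be the stack of prestable genus zero curves with marked points $p_0,p_1,p_\infty$, the last two on one component, and with a degree in $\ZZ^r$ assigned to each component, the total being $d$. It is \'etale over the smooth stack of prestable curves, and the virtual class of $G_d$ is defined by an obstruction theory relative to $\mathfrak M$. In genus zero, a line bundle trivialized at $p_\infty$ is determined by its multidegree, up to a unique isomorphism. Hence $\epsilon^*\cN$ is pulled back from $\mathfrak M$, and the formula for $\tau_d$ defines a rational section $\tau$ on $\mathfrak M$.

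A general point of a boundary divisor of $\mathfrak M$ is a curve with one tail, of some degree $b$. A versal smoothing is the blowup of a point in the special fiber of $\PP^1\times\Spec\CC[[t]]$. Let $F$ be the exceptional curve. The line bundle of the prescribed multidegree is the pullback of $\cO((D,d))$ twisted by $-(D,b)F$. So $\sigma$ has a pole of order $(D,b)$ along $F$. Thus $\tau$ has order $(D,b)$ if $p_0\in F$, and order $0$ otherwise. In other words,
\[\dv\tau=\sum_b(D,b)\,\mathfrak D_b,\]
where $\mathfrak D_b$ is the divisor on which a node separates $p_0$ from $p_1,p_\infty$, with degree $b$ on the side of $p_0$.

It follows that $\tau$ trivializes $\epsilon^*\cN$ outside $\epsilon^{-1}(\cE_\kappa)$. Let $c_1(\cN,\tau)$ be the corresponding first Chern class with supports. The splitting property of virtual classes \cite{Behrend} gives, in $A_{n-1}(\epsilon^{-1}(\cE_\kappa))_\QQ$,
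\[c_1(\cN,\tau)\cap[G_d]^{\vir}=\sum_{b\ne0}(D,b)\,gl_*\,\iota^!\big([G_{d-b}]^{\vir}\times[\overline M_{0,2}(X/Y,b)]^{\vir}\big),\]
where $gl$ is the gluing map. Push this forward by $\epsilon$. Since $\iota^!$ commutes with proper pushforward, Lemma \ref{push} turns the right side into the one in the Proposition.

For the left side, an invertible section of $\epsilon^*\cN$ over $\cU_\kappa\setminus\cE_\kappa$ descends to the Stein factorization. This proves the first assertion. By the projection formula and Lemma \ref{push}, the left side pushes forward to the divisor of $\tau_d$ on $\widehat V_d$, and then to $\dv\tau_d$.
\end{proof}

\subsection{Proof of Theorem \ref{formula}}
Let $(s,x)$ be a general point of $\Gamma_j$, so that $\tilde s$ has degree $d^{(j)}$. If the degree $d=d^{(j)}+b$ contributes to (\ref{def}), then $V_d$ has a point over $s$. Since $\epsilon$ is proper, so does $G_d$. Then $b$ is the total degree of the trees, and its coordinates are nonnegative. So the entries of $\Delta$ and $B_D$ are polynomials.

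For $d=d^{(j)}$, no point of $G_d$ over $s$ has a tree. By properness, $G_d=H_d$ over a neighborhood of $s$. As $H_d\to X$ is smooth, $[V_d]\circ[Z_i]$ is there the pushforward of the reduced cycle $[H_d\times_XZ_i]$. The map $H_d\times_XZ\to\cE_\kappa$ is injective, so the multiplicity along $\Gamma_j$ is $1$ for $i=j$ and $0$ otherwise. Hence $\Delta(0)=1$.

Now take the multiplicity along $\Gamma_j$ in Proposition \ref{relation}, multiply by $q^{d-d^{(j)}}$, and sum over $d$. We obtain
\begin{equation}\label{linear}
B_D(q)=\Delta(q)\,Q_D(q),
\end{equation}
which is the desired formula. \qed

\medskip
Because $\Delta$ is invertible over $\ZZ[[q]]$, the cycles $c_b=(D,b)L_b$ have integer coefficients.

\section{The logarithmic form}\label{log}

To pass from rational functions to logarithmic derivatives, we apply Proposition \ref{relation} near the curves $s(v^p)$ and localize. Let $p$ be an odd prime.

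\subsection{Localization modulo $p$}
Let $H_*$ denote Borel--Moore homology with coefficients in $\FF_p$, and let $z\in H^2(B\mu_p;\FF_p)$ be the standard generator. Suppose $\mu_p$ acts on a separated algebraic space $T$ of finite type. The action is free outside $T^{\mu_p}$, so $z$ is nilpotent there. Therefore the pushforward
\[H_*(T^{\mu_p})\otimes H^*(B\mu_p)\to H_*^{\mu_p}(T)\]
becomes an isomorphism after inverting $z$. For $\alpha\in H^{\mu_p}_{2a}(T)$, let $\loc_j\alpha\in H_{2j}(T^{\mu_p})$ be the coefficient of $z^{j-a}$ in its preimage. The definition, the projection formula and the self-intersection formula give the following rules.
\begin{enumerate}
\item $\loc$ commutes with proper pushforward, restriction to invariant open subsets, and exterior product with a cycle on a space with trivial action.
\item Let $\eta$ be an equivariant cohomology class of degree $2c$ with supports, whose restriction to $T^{\mu_p}$ is a nonequivariant class $\eta_0$. Then $\loc_{j-c}(\eta\cap\alpha)=\eta_0\cap\loc_j\alpha$ in the homology of the fixed part of the support.
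\item If $T$ is smooth and $T^{\mu_p}$ has pure dimension $j$ and normal weights $w_i\in\FF_p^*$, then $\loc_j[T]=\prod w_i^{-1}\,[T^{\mu_p}]$.
\end{enumerate}

\subsection{A congruence}

\begin{prop}\label{congruence}
We have $c_{pb}\equiv c_b\pmod p$ for every $b\neq0$.
\end{prop}
\begin{proof}
Let $\mu_p$ act on $\cU_{p\kappa}$ by rotating $\PP^1$. By Lemma \ref{good}(3), the map $s(v)\mapsto s(v^p)$ identifies $\cU_\kappa$ with the fixed locus. Write $V'_d$ and $\tau'_d$ for the objects on $\cU_{p\kappa}$, and keep $V_d$, $\tau_d$ and $n$ for those on $\cU_\kappa$.

At a fixed point $f(v^p)$ of the smooth space $\cU^\circ_{p\kappa}$, each nontrivial character occurs in the tangent space with multiplicity $h^0(f^*T_X(-1))=\kappa$. So the product of the normal weights is $((p-1)!)^\kappa=(-1)^\kappa$ in $\FF_p$. By Lemma \ref{dim}, a class in $H_{2n}(\cU_\kappa)$ is determined by its restriction to $\cU^\circ_\kappa$. Rules (1) and (3) give
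\[\loc_n[V'_d]=\begin{cases}(-1)^\kappa[V_{d/p}]&\text{if }d\in p\ZZ^r,\\0&\text{otherwise.}\end{cases}\]
Convolution with $\zeta\in\cZ$ consists of an exterior product, a cap product with the class of the diagonal of $X$, and a proper pushforward. The action on $X$ is trivial, so rules (1) and (2) give
\[\loc_{n-1}([V'_d]\circ\zeta)=(\loc_n[V'_d])\circ\zeta.\]

Next let $T$ be the normalization of $V'_{pd}$. Its fixed locus is finite over $\cU_\kappa$. By the same argument, $\loc_n[T]$ is $(-1)^\kappa$ times the closure of $H_d\cap\cU^\circ_\kappa$ in $T^{\mu_p}$. The section $\tau'_{pd}$ is invariant, because $p$ divides $(D,pd)$. It is invertible away from the preimage of $\cE_{p\kappa}$, and it restricts to $\tau_d$ on $H_d\cap\cU^\circ_\kappa$. Moreover, $\mu_p$ acts trivially on $\cN$ over the fixed locus. So rule (2) applies to $c_1(\cN,\tau'_{pd})$, and pushing forward we get
\[\loc_{n-1}(\dv\tau'_{pd})=(-1)^\kappa\dv\tau_d\quad\text{in }H_{2n-2}(\cE_\kappa).\]

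Proposition \ref{relation} in degree $pd$ is an equality of integral cycles of top dimension on $\cE_{p\kappa}$. It holds equivariantly, since forgetting the action is injective in top degree. Applying $\loc_{n-1}$ to it, we find
\[\dv\tau_d\equiv\sum_{b\ne0}[V_{d-b}]\circ c_{pb}\pmod p\]
as cycles on $\cE_\kappa$. Taking multiplicities along the $\Gamma_j$ gives $B_D\equiv\Delta\sum_bc_{pb}q^b$. Compare this with Equation (\ref{linear}), and use that $\Delta$ is invertible over $\FF_p[[q]]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $j$, let $\ell_b$ be the coefficient of $Z_j$ in $L_b$, and consider the closed form
\[\omega=d\Big(\sum_b\ell_bq^b\Big)=\sum_{i,b}b_i\ell_b\,q^b\,\frac{dq_i}{q_i}.\]
Its coefficients are integers, and $\det\Delta\cdot\omega$ is a polynomial form by Equation (\ref{linear}). The Cartier operator sends the reduction of $\omega$ modulo $p$ to
\[\sum_{i,b}pb_i\ell_{pb}\,q^b\,\frac{dq_i}{q_i},\]
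which equals $\omega$ by Proposition \ref{congruence}. By Cartier's theorem \cite[\S7]{Katz}, a closed rational $1$-form fixed by this operator is $d\log g$ for a rational function $g$.

Let $P_1,\dots,P_l$ be the distinct absolutely irreducible factors of $\det\Delta$, normalized by $P_a(0)=1$. They are defined over a number field $K$. For almost all primes $\mathfrak p$ of $K$, their reductions are distinct and absolutely irreducible. If an irreducible polynomial occurs in $g$ with exponent prime to $p$, then $d\log g$ has a pole along it, so it is one of the $P_a$. Hence
\[\omega\equiv\sum_an_a\,d\log P_a\pmod{\mathfrak p},\qquad n_a\in\FF_p.\]
The equation $\omega=\sum_ar_a\,d\log P_a$ is a finite linear system over $K$ in the unknowns $r_a$, and the forms $d\log P_a$ are linearly independent. Being solvable modulo almost all $\mathfrak p$, it has a unique solution in $K$, and this solution reduces into the prime field for almost all $\mathfrak p$. By Chebotarev's theorem, $r_a\in\QQ$.

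By uniqueness, Galois conjugate factors have the same $r_a$. Grouping them and letting $j$ vary, we obtain
\[\sum_bL_b\,q^b=-\sum_PR_P\log P,\]
where $P$ runs over the irreducible factors of $\det\Delta$ in $\ZZ[q]$ with $P(0)=1$, and $R_P\in\cZ\otimes\QQ$. Applying $\partial_D$ proves Theorem \ref{main} and the last sentence of Theorem \ref{formula}. \qed

\subsection{Proof of Corollary \ref{growth}}
The formula in the Corollary implies that the $L_d$ are bounded. Conversely, suppose that they grow subexponentially. Then $\sum L_dq^d$ is holomorphic on the open unit polydisc, so no $P$ with $R_P\ne0$ vanishes there. The average of $\log|P|$ over the torus $|q_i|=t$ is thus $\log|P(0)|=0$ for $t<1$, and by continuity for $t=1$.

An irreducible integer polynomial with this property, other than a variable, is a cyclotomic polynomial in a Laurent monomial, up to a sign and a monomial factor \cite{Boyd}. Since $P(0)=1$, the polynomial $P$ divides $1-q^\alpha$ for some $\alpha$ with nonnegative coordinates. By M\"obius inversion, $\log P$ is a finite integral combination of terms of the form $\log(1-q^{\alpha'})$. \qed

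\section{Examples}\label{examples}

\subsection{The standard flop}
Let $X=\PP(\cO(-1)^{\oplus(l+1)}\oplus\cO)$ over $\PP^l$, let $\pi$ contract the zero section, and let $D$ be the hyperplane class of $\PP^l$. This is already a rational model, and $Z=\PP^l\times\PP^l$. Near the singular point, a map to $Y$ is a matrix $x(v)\otimes y(v)$ of rank at most one, and its lift is determined by $[x(v)]\in\PP^l$.

At a general point of $\Gamma_1$, the matrix has a simple zero at $v=0$. The factor $v$ can be placed in $y$ or in $x$, so only $b=0$ and $b=1$ occur in (\ref{def}). For $b=1$, the transversal coordinate is $x(0)\in\mathbb A^{l+1}$. In this direction $V_{d^{(1)}+1}$ is the blowup of the origin, its exceptional divisor is $\Gamma_1$, and $\tau$ has a simple zero along it. The blowup maps onto a subbundle $\cO(-1)\subset\cO(-1)^{\oplus(l+1)}$. Its intersection number with the zero section is $\int_{\PP^l}c_l(\cO(-1)^{\oplus l})=(-1)^l$. Hence
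\[\Delta=1+(-1)^lq,\qquad B_D=q,\qquad L_d=\frac{(-1)^{(l+1)(d-1)}}{d}\,[Z],\]
in agreement with the multiple cover formula of \cite{LLW}.

\subsection{Symplectic resolutions}
Let $X_0$ be a conical symplectic resolution. It is semismall. An ample class gives an equivariant smooth deformation $X\to\mathbb A^1$ of $X_0$, to which all line bundles extend. It has trivial canonical class, and its affinization is projective and is an isomorphism away from $X_0$; see \cite{Kaledin}, \cite[\S2]{BPW}. So $X$ is a small crepant resolution.

The virtual class for $X_0$ is the Gysin restriction of the one for $X$, and the latter is supported over $0\in\mathbb A^1$. If the base has weight $-\hbar$, Theorem \ref{main} therefore reads
\[D\ast{}=D\cup{}+\hbar\sum_P\frac{\partial_DP}{P}\,R_P\]
in the equivariant cohomology of $X_0$, where the $R_P$ are Lagrangian Steinberg correspondences. For the cotangent bundle of a flag variety, \cite{Su} identifies the polynomials as factors of the $1-q^{d(\alpha)}$, where $d(\alpha)$ is the curve class attached to a root $\alpha$, and computes the operators in the stable basis.

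\subsection{A semismall resolution}\label{sharp}
Let $X$ be the total space of $\cO(-1)\oplus\cO(-2)$ over $\PP^2$, and let $D$ be the hyperplane class. The affinization of $X$ is crepant, semismall and an isomorphism in codimension one, but $\dim Z=\dim X$. By \cite{KP},
\[\sum_{d>0}\langle D,D,D^2\rangle_{0,3,d}\,q^d=\frac12\sum_{d>0}\binom{2d}{d}(-q)^d=\frac12\left(\frac1{\sqrt{1+4q}}-1\right).\]
This function is not rational, so the bound $\dim Z\le m-1$ in Theorem \ref{main} is sharp.

\end{document}
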